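# Isometric immersions into Teichmüller space are holomorphic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Antonakoudis proved that every totally geodesic isometry from the Poincaré disk to Teichmüller space is holomorphic or anti-holomorphic. We remove the hypothesis that the map is totally geodesic, and we allow any Riemannian source. If a Riemannian manifold of dimension at least two admits a $C^1$ isometric immersion into Teichmüller space, then it is a surface and the immersion is a holomorphic curve. The proof rests on a transcendence theorem for the unit sphere of the Teichmüller norm.

## 1. Introduction

Let $\mathcal T=\mathcal T_{g,n}$, with $3g-3+n\ge1$, carry the Teichmüller metric, which equals the Kobayashi metric [R]. Write $T_X$ for the tangent space at $X$. Let $\mathbb{CH}^1$ be the unit disk with the metric $|dz|/(1-|z|^2)$.

### Previous results

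- A holomorphic map $\mathbb{CH}^1\to\mathcal T$ whose derivative is isometric at one point is a Teichmüller disk [EKK].
- Antonakoudis [A1] proved that every *totally geodesic* isometry $\mathbb{CH}^1\to\mathcal T$ is holomorphic or anti-holomorphic. He deduced the same for totally geodesic isometries between Teichmüller spaces.
- He also excluded *holomorphic* Kobayashi-isometric immersions into $\mathcal T$ of bounded symmetric domains of complex dimension at least two [A2].
- Benirschke and Serván [BS] showed that *distance-preserving* maps $\mathcal T_{h,m}\to\mathcal T$, for $2h+m\ge5$, are covering constructions up to a change of orientation.
- Wright [W] proved algebraicity and finiteness for *complex totally geodesic* submanifolds of dimension at least two. A recent preprint of Jia [J] shows that those of dimension at least three are covering constructions.

Each of these results assumes holomorphicity or total geodesy. Our main theorem assumes neither.

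### New results

An *isometric immersion* is a $C^1$ map $f$ with $\|df(u)\|=|u|$ for every tangent vector $u$.

**Theorem A.** *Let $M$ be a connected manifold of dimension at least two with a continuous Riemannian metric, and let $f:M\to\mathcal T$ be an isometric immersion. Then $\dim M=2$, and $f$ is holomorphic for a complex structure on $M$ compatible with the metric. The same conclusion holds for Finsler metrics whose unit balls are semialgebraic.*

Conversely, the induced metric on any immersed holomorphic curve is Riemannian. So the Riemannian submanifolds of $\mathcal T$ of dimension at least two are exactly the holomorphic curves.

**Corollary.**

1. *Every isometric immersion $\mathbb{CH}^1\to\mathcal T$ is holomorphic or anti-holomorphic, and parametrizes a Teichmüller disk. In particular it is automatically totally geodesic.*
2. *Every isometric immersion of a connected complex Finsler manifold into $\mathcal T$ is holomorphic or anti-holomorphic.*
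3. *Let $M$ be a connected smooth Riemannian manifold of dimension at least two, not necessarily complete. The image of any locally distance-preserving map $M\to\mathcal T$ lies in a Teichmüller disk. In particular $M$ is a surface of curvature $-4$.*
4. *No continuous map from a Riemannian manifold of dimension at least three to $\mathcal T$ preserves the lengths of all curves.*

As I recall, part 1 and the non-existence of isometrically immersed Hermitian manifolds of higher dimension are among the open questions that close [A3].

Folding the disk along a diameter shows that $C^1$ cannot be weakened to Lipschitz in part 1. Theorem A is also not a formal consequence of the "disk-rigidity" used in [A1]: the complex ball is disk-rigid and contains real hyperbolic planes.

These results follow from a statement about a single tangent space. An *algebraic arc* in a real vector space is a real-analytic immersed arc contained in a real algebraic curve.

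**Theorem B.** *There is a countable family $\mathcal N$ of locally closed complex submanifolds of $\mathcal T$, including $\mathcal T$ itself, with the following property. For $X\in\mathcal T$ put*
$$E_X=\bigcap_{X\in N\in\mathcal N}T_XN .$$
*Then every algebraic arc in the unit sphere of $E_X$ lies in a complex line through the origin.*

Outside countably many submanifolds of positive codimension, $E_X=T_X$. At such points the only real two-planes on which the Teichmüller norm is Euclidean are the complex lines. I do not decide whether this last assertion holds at the exceptional points. Theorem A does not need it.

### Method

As in [A1], we complexify, but here we complexify an arc of quadratic differentials on a fixed surface. Ax–Schanuel and a convexity inequality show that the arc dual to an algebraic arc is algebraic (§3). Its periods then lie in a constant Hodge structure (§4). Deforming $X$ gives a linear relation among these periods (§5). This relation rules out poles at infinity, which proves Theorem B (§6).

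The equality case in §3 resembles Forni's spectral gap argument [F]. The filtration in §6 is in the spirit of the level graphs of [BCGGM].

## 2. Background

### Quadratic differentials

Regard $X$ as a compact surface with marked points. Let $Q(X)$ be the space of quadratic differentials that are holomorphic except for at most simple poles at the marked points, with norm $\|q\|=\int_X|q|$. Then $T_X=Q(X)^*$ with the dual norm. The formula
$$v_q(\varphi)=\int_X\varphi\,\bar q/|q|$$
defines a homeomorphism $q\mapsto v_q$ between the unit spheres.

For $q\ne0$, let $\hat X_q\to X$ be the canonical double cover, possibly disconnected, on which $q=\omega^2$. Let $\Sigma$ be the preimage of the zeros and marked points. With a minus sign denoting the odd part for the deck involution, put
$$H=H^1(\hat X_q,\Sigma;\mathbb C)^-,\qquad H_{\rm abs}=H^1(\hat X_q;\mathbb C)^-,\qquad W=\ker(H\to H_{\rm abs}).$$
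Let $F\subset H$ be the space of odd holomorphic one-forms. Then $F\cap W=0$. We use the same letter for a form and its class.

For an odd closed form $\alpha$ on $\hat X_q\setminus\Sigma$ and $u\in H$, set
$$\langle\alpha,u\rangle=\frac i4\int_{\hat X_q}\alpha\wedge\tilde u,$$
where $\tilde u$ is a closed representative of $u$ vanishing near $\Sigma$. The same formula gives a skew pairing on $H_{\rm abs}$. The Hermitian form $h(x,y)=\langle x,\bar y\rangle$ is positive on $H^{1,0}_{\rm abs}$ and negative on $H^{0,1}_{\rm abs}$. For $\eta\in F$ write $\|\eta\|^2=h(\eta,\eta)=\int_X|\eta|^2$. Thus $\|\omega\|^2=\|q\|$.

The class $\omega\in H$ gives the usual period coordinates on the stratum of $q$. The projection $\pi$ from the stratum to $\mathcal T$ satisfies
$$d\pi(u)(\varphi)=\langle\varphi/\omega,u\rangle,\qquad d\pi(\bar\omega)=v_q,\qquad \ker d\pi\subset F. \tag{1}$$
These facts are standard (compare [KW]). The form $\omega+\epsilon\tilde u$ defines a complex structure with Beltrami coefficient $\epsilon\tilde u^{0,1}/\omega+O(\epsilon^2)$, which gives the first formula. The Teichmüller deformation $\omega+\epsilon\bar\omega$ gives the second. For the third, the forms $\varphi/\omega$ include all odd meromorphic forms with at most simple poles on $\Sigma$, and the annihilator of those forms is $F$.

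### Hodge theory

Let $\mathbb V$ be an admissible graded-polarizable integral variation of mixed Hodge structure on a smooth irreducible variety $B$. The spaces $H$ and $H_{\rm abs}$ form such variations in algebraic families. Let $G$ be the identity component of the Zariski closure of the monodromy group, and $\mathfrak g$ its Lie algebra. We use three theorems.

**(H1) Fixed part** [D, SZ]. The monodromy invariants form a constant subvariation.

**(H2) Monodromy** [D, An]. At every point $b$, $\mathfrak g$ is a mixed Hodge substructure of $\operatorname{End}\mathbb V_b$. If $\mathbb V$ is pure, $G$ is semisimple.

For the third, consider the algebraic bundle of isomorphisms $\mathbb V_b\to\mathbb V_{b_0}$, with its de Rham algebraic structure. Parallel transport defines a leaf $\mathcal L$ of this bundle. Its Zariski closure $\Omega$ is a torsor under the Zariski closure of the monodromy group [BT, §2]. Near the identity over $b_0$, it is parametrized analytically by $B\times G$, through $(b,k)\mapsto k\circ(\text{parallel transport})$.

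**(H3) Ax–Schanuel** [BT, Theorem 1.1 in the numbering of the main Ax–Schanuel statement, §1.2; BCFN, Theorem A]. Let $Y\subset\Omega$ be an irreducible algebraic subvariety and $Y'$ a component of $Y\cap\mathcal L$. If $\dim Y-\dim Y'<\dim G$, then the projection of $Y'$ is not Zariski dense in $B$.

In particular, if a nonconstant real-analytic arc is Zariski dense in $B$, then the Zariski closure of its lift to $\mathcal L$ has dimension at least $\dim G+1$.

## 3. The dual of an algebraic arc is algebraic

In §§3–4, $X$ is arbitrary and $\theta\mapsto v_\theta$ is an algebraic arc in the unit sphere of $T_X$. Let $q_\theta$ be the unit differential with $v_{q_\theta}=v_\theta$. We freely shrink the parameter interval.

### Analyticity

Partition $Q(X)\setminus\{0\}$ into finitely many smooth locally closed subvarieties, each contained in one stratum, over which the pairs $(\hat X_q,\Sigma)$ form smooth algebraic families. If finitely many locally closed sets cover an interval, one has interior. So we may assume that all $q_\theta$ lie in one piece $S$. On $S$, the norm $\|q\|=h(\omega,\omega)$ is real-analytic.

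The function
$$\Phi_\theta(q)=2\operatorname{Re}v_\theta(q)-\|q\|^2
=1-(\|q\|-1)^2-2\big(\|q\|-\operatorname{Re}v_\theta(q)\big)$$
has its maximum at $q_\theta$. This maximum is nondegenerate on $S$. Indeed, take a smooth path $q(s)$ in $S$ through $q_\theta$ with velocity $\varphi\ne0$. Fatou's lemma gives
$$\liminf_{s\to0}\frac{\|q(s)\|-\operatorname{Re}v_\theta(q(s))}{s^2}\ \ge\ \frac12\int_X\big(\operatorname{Im}(\varphi/q_\theta)\big)^2|q_\theta| .$$
The right side is positive unless $\varphi\in\mathbb Rq_\theta$. In that case $(\|q(s)\|-1)^2$ has exact order $s^2$.

By the implicit function theorem, $q_\theta$ is real-analytic in $\theta$.

### Complexification

Let $\bar X$ be the conjugate surface and $\bar S\subset Q(\bar X)$ the conjugate variety. Let $Z$ be the Zariski closure of the arc
$$c(\theta)=(q_\theta,\bar q_\theta,v_\theta,\bar v_\theta)\in S\times\bar S\times T_X\times T_{\bar X}.$$
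It is irreducible. Write its points as $(q,q^*,v,v^*)$, and write $\omega^*$ for the square root of $q^*$.

By hypothesis, $(v,v^*)$ lies on a complex algebraic curve. Choose $\theta_0$ so that $c(\theta_0)$ is a smooth point of $Z$ and the complexified parameter $\theta$ is a local coordinate on that curve. Denote the points of the curve by $(v_\theta,v_\theta^*)$.

The double covers for $q$ and for $q^*$ give two variations on the smooth locus of $Z$. Along $c$ the two covers are conjugate. Their cohomology groups are therefore identified, and $\omega^*=\bar\omega$. Their Weil operators on $H_{\rm abs}$ are $J$ and $-J$, where $J=i$ on $H_{\rm abs}^{1,0}$.

Let $G\subset\operatorname{Sp}(H_{\rm abs})\times\operatorname{Sp}(H_{\rm abs})$ be the connected algebraic monodromy group of the sum of the two pure variations. The involution
$$\sigma(q,q^*,v,v^*)=(\overline{q^*},\bar q,\overline{v^*},\bar v)$$
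preserves $Z$, fixes $c$, and exchanges the two local systems. Hence $\mathfrak g$ is invariant under exchange of the two factors. It is also defined over $\mathbb Q$.

**Proposition 1.** *For every $(\xi_1,\xi_2)\in\mathfrak g$ we have $\xi_1\omega_\theta=\xi_2\omega_\theta$ in $H_{\rm abs}$. Moreover, $Z$ is a curve.*

**Proof.** *Step 1: applying Ax–Schanuel.* Let $Y\subset\Omega$ be the Zariski closure of the lift of $c$. A point of $\Omega$ consists of a point of $Z$ and two frames $e_1,e_2$. The following algebraic equations hold on the lifted arc, and hence on $Y$:
$$v(\omega\eta)=\langle e_1\eta,e_2\omega^*\rangle,\qquad
v^*(\omega^*\eta^*)=\langle e_1\omega,e_2\eta^*\rangle,\qquad
\langle e_1\omega,e_2\omega^*\rangle=1. \tag{2}$$
Here $\eta$ and $\eta^*$ range over the odd holomorphic forms on the respective covers.

Use local flat trivializations, so that the frames become an element $k=(k_1,k_2)\in G$. Put
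$$N_k(q,q^*)=\langle k_1\omega,k_2\omega^*\rangle,\qquad
\Phi_{\theta,k}(q,q^*)=v_\theta(q)+v^*_\theta(q^*)-N_k(q,q^*)^2 .$$
If $\varphi$ is tangent to $S$, the corresponding derivative of the class $\omega$ is $\varphi/2\omega$. This form is holomorphic, because $\varphi/q$ has at most simple poles on $X$, all at zeros of $q$. So (2) implies that $(q,q^*)$ is a critical point of $\Phi_{\theta,k}$ on $S\times\bar S$, with critical value $1$.

The function $\Phi_{\theta_0,1}$ is the complexification of $\Phi_{\theta_0}$, so its critical point is nondegenerate. For $(\theta,k)$ near $(\theta_0,1)$ there is therefore a unique nearby critical point, and it depends holomorphically on $(\theta,k)$. Thus $Y$ is locally contained in a graph, which is a manifold of dimension $\dim G+1$.

By (H3), $Y$ locally equals this graph. Consequently **the critical point of $\Phi_{\theta,k}$ satisfies (2) for all $(\theta,k)$ near $(\theta_0,1)$.**

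*Step 2: convexity.* Fix a real $\theta$ near $\theta_0$. Let $A$ be real with $(A,-A)\in\mathfrak g$. We claim that $A\omega_\theta=0$.

The operator $L=iA$ is self-adjoint for $h$. For small real $s$ put $k_s=(e^{sL/2},e^{-sL/2})\in G$. Then
$$N_{k_s}(q,\bar q)=h(\omega,e^{sL}\omega)$$
is real. By the real implicit function theorem and uniqueness, the critical point of $\Phi_{\theta,k_s}$ has the form $(q(s),\overline{q(s)})$. Let $\omega(s)$ be the square root of $q(s)$. Equation (2) gives
$$v_\theta(\omega(s)\eta)=h(\eta,e^{sL}\omega(s)) \tag{3}$$
for every odd holomorphic form $\eta$ on $\hat X_{q(s)}$.

Set $p_s(r)=h(\omega(s),e^{rL}\omega(s))$. The critical value is constant, and $N_{k_s}=1$ at the critical point. Differentiating the critical value in $s$ therefore gives $p_s'(s)=0$. Taylor expansion in $r$ about $r=s$ yields
$$p_s(0)-p_s(2s)=O(|s|^3). \tag{4}$$

Write $e^{sL}\omega(s)=\alpha_s+\bar\beta_s$, with $\alpha_s,\beta_s$ holomorphic on $\hat X_{q(s)}$. Then
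$$p_s(0)=\|\omega(s)\|^2,\qquad p_s(2s)=\|\alpha_s\|^2-\|\beta_s\|^2 .$$
Take $\eta=\alpha_s$ in (3). Since $\|v_\theta\|=1$, we get $\|\alpha_s\|^2\le\int_X|\omega(s)||\alpha_s|$. Hence
$$\int_X\big(|\alpha_s|-|\omega(s)|\big)^2+\|\beta_s\|^2\ \le\ p_s(0)-p_s(2s). \tag{5}$$

Write $L\omega_\theta=\alpha+\bar\beta$ with $\alpha,\beta$ holomorphic. As $s\to0$, we have $(\alpha_s-\omega(s))/s\to\alpha$ and $\beta_s/s\to\beta$. Divide (5) by $s^2$. By (4) and Fatou's lemma,
$$\int_X\big(\operatorname{Re}(\alpha/\omega_\theta)\big)^2|q_\theta|+\|\beta\|^2=0 .$$
So $\beta=0$, and the meromorphic function $\alpha/\omega_\theta$ on $X$ is an imaginary constant. That constant equals $h(L\omega_\theta,\omega_\theta)$, which is real. Thus $L\omega_\theta=0$, proving the claim.

*Step 3: conclusion.* Let $\xi=(\xi_1,\xi_2)\in\mathfrak g$. By the exchange symmetry, $\xi_1-\xi_2$ is a complex combination of operators $A$ as in Step 2. It therefore kills both $\omega_\theta$ and $\bar\omega_\theta$. This proves the first assertion.

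The derivative of $N_k$ at $k=1$ in the direction $\xi$ is the function $\langle(\xi_1-\xi_2)\omega,\omega^*\rangle$. Since $\xi_1-\xi_2$ is skew for the pairing, this function vanishes at $(q_\theta,\bar q_\theta)$ together with its differential. So the critical point has zero derivative with respect to $k$ at $(\theta,1)$.

Thus $Y\to Z$ has rank at most one along the lifted arc. These points are smooth and Zariski dense in $Y$, and the map is dominant. Hence $\dim Z=1$. ∎

## 4. The periods lie in the fixed part

We now use relative cohomology. Choose a connected finite étale cover $C$ of the smooth locus of $Z$ on which the monodromy $(\rho_1,\rho_2)$ on $H\oplus H$ has connected Zariski closure $\tilde G$. The group $\tilde G$ surjects onto $G$. It acts trivially on $W\oplus W$, where the monodromy is finite.

Lift the arc to the universal cover of $C$. By parallel transport in the respective local systems, $\omega$ and $\omega^*$ become holomorphic $H$-valued functions there. By (1) and analytic continuation,
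$$v(\varphi)=\langle\varphi/\omega,\omega^*\rangle=d\pi_q(\omega^*)(\varphi)\qquad(\varphi\in Q(X)). \tag{6}$$
In this formula, and from now on, we view the vector $\omega^*\in H$ as a class on $\hat X_q$.

**Proposition 2.** *The classes $\omega_\theta$ lie in the rational subspace $K\subset H$ of $\rho_1$-invariants.*

**Proof.** *Absolute classes.* Since $C$ is a curve, analytic continuation shows that the span of the $\omega_\theta$ in $H_{\rm abs}$ is $\rho_1$-invariant. By Proposition 1 and the connectedness of $G$, this span lies in
$$K'=\{x\in H_{\rm abs}:k_1x=k_2x\text{ for all }k\in G\}.$$
The subspace $K'$ is rational and $G$-invariant.

By (H2), $\mathfrak g_{\mathbb R}=\mathfrak k\oplus\mathfrak p$, where $\mathfrak k$ commutes and $\mathfrak p$ anticommutes with $(J,-J)$. Also by (H2), $(\xi_1,\xi_2)\in\mathfrak p$ implies $(J\xi_1,-J\xi_2)\in\mathfrak p$. For $x\in K'$ this gives both $\xi_1x=\xi_2x$ and $\xi_1x=-\xi_2x$. So $\mathfrak p$ kills $K'$.

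The algebra $\mathfrak k$ preserves the Hodge inner product. Hence a finite-index subgroup of the monodromy group preserves both a lattice and a positive definite form on $K'$. The monodromy on $K'$ is thus finite, and $G$ acts trivially on $K'$.

*Relative classes.* Continuing (6) around a loop $\gamma$ gives
$$\big(\rho_1(\gamma)^{-1}\rho_2(\gamma)-1\big)\bar\omega_\theta\in\ker d\pi\subset F .$$
By the absolute case this vector also lies in $W$, so it is zero. Conjugating and passing to the Zariski closure, we obtain
$$\xi_1\omega_\theta=\xi_2\omega_\theta\in W\qquad\text{for all }\xi\in\tilde{\mathfrak g}=\operatorname{Lie}\tilde G. \tag{7}$$

The kernel $\mathfrak u$ of $\tilde{\mathfrak g}\to\mathfrak g$ is the weight $-1$ part of $\tilde{\mathfrak g}$. By (H2), it is a Hodge substructure of $\operatorname{Hom}(H_{\rm abs},W)^2$. It is therefore stable under $(\xi_1,\xi_2)\mapsto(\xi_1J,-\xi_2J)$. Since $J\omega_\theta=i\omega_\theta$ in $H_{\rm abs}$, applying (7) to both elements gives $\xi_1\omega_\theta=0$ for $\xi\in\mathfrak u$.

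Finally, the linear map $\xi\mapsto\xi_1\omega_\theta$ vanishes on commutators, because $\tilde{\mathfrak g}$ kills $W$. It factors through the semisimple algebra $\mathfrak g$, so it is zero. ∎

By (H1), the space
$$U=K\cap F$$
is independent of the point of $C$. Analytic continuation gives
$$\omega\in U,\qquad\omega^*\in\bar U \tag{8}$$
everywhere. The form $h$ is flat, and it is definite on $U$ and on $\bar U$. So for any fixed norm $|\cdot|$ on $H$,
$$|\omega|^2\asymp\|q\|,\qquad|\omega^*|^2\asymp\|q^*\|. \tag{9}$$

## 5. Deforming the surface

We now define the family $\mathcal N$. The definition does not depend on $X$ or on the arc.

Fix a countable atlas of period charts for all strata over $\mathcal T$. Choose a chart $O$, an integer $m\ge1$, rational subspaces $K,R_1,\dots,R_l$ of the corresponding space $H$, and integers $d,d_1,\dots,d_l$. Let $\mathcal A\subset O^m$ be the set of tuples $(x_1,\dots,x_m)$ such that:

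- $\pi(x_1)=\dots=\pi(x_m)$;
- every period vector $\omega_{x_i}$ lies in $K$;
- the spaces $K\cap F_{x_i}$ all equal one space $U$, with $\dim U=d$ and $\dim(U\cap R_j)=d_j$ for all $j$.

These are holomorphic equations and rank conditions, so $\mathcal A$ is a locally closed analytic set. By the constant rank theorem and induction on dimension, $\mathcal A$ is a countable union of complex manifolds $\mathcal A_\nu$, each of which $\pi$ maps submersively onto a locally closed complex submanifold of $\mathcal T$.

Let $\mathcal N$ consist of $\mathcal T$ and all these images. There are countably many choices, so $\mathcal N$ is countable.

Return to the arc, and assume from now on that $v_\theta\in E_X$. Shrink the arc so that all $q_\theta$ lie in one chart $O$. Let $K$ and $U$ be as in §4.

**Proposition 3.** *There is a complex-linear map $E_X\to\operatorname{Hom}(U,H/U)$, $v\mapsto B_v$, such that*

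*(a) $B_{v_\theta}\omega_\theta=\bar\omega_\theta \bmod U$ for all $\theta$;*

*(b) $B_v(U\cap R)\subset(R+U)/U$ for all $v\in E_X$ and all rational subspaces $R\subset H$.*

**Proof.** Each condition is affine-linear in $B$, and $B$ ranges over a finite-dimensional space. It therefore suffices to treat finitely many parameters $\theta_1,\dots,\theta_m$ and subspaces $R_1,\dots,R_l$.

The tuple $(q_{\theta_1},\dots,q_{\theta_m})$ lies in one of the corresponding manifolds $\mathcal A_\nu$. By the definition of $E_X$, we can lift $E_X$ complex-linearly to the tangent space of $\mathcal A_\nu$ at this tuple. On $\mathcal A_\nu$, the spaces $U$ and $U\cap R_j$ form holomorphic subbundles of the trivial bundle $H$. Let $B_v$ be the derivative of $U$ along the lift of $v$. Then (b) holds for each $R_j$.

Let $u$ be the derivative of the $i$-th period vector along the lift of $v_{\theta_i}$. This period vector is a section of $U\subset K$. Hence $u\in K$ and $u\bmod U=B_{v_{\theta_i}}\omega_{\theta_i}$. Also
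$$d\pi(u)=v_{\theta_i}=d\pi(\bar\omega_{\theta_i}).$$
Since $K$ is real, (1) gives $u-\bar\omega_{\theta_i}\in K\cap F=U$. This is (a). ∎

By analytic continuation, on the whole universal cover of $C$ we have
$$v\in E_X,\qquad\omega^*\bmod U=B_v\omega. \tag{10}$$

## 6. Behaviour at infinity and proof of Theorem B

The maps $q,q^*,v,v^*$ are vector-valued meromorphic functions on the smooth compactification of $C$. The order of such a function at a point is the least order of its coordinates.

**Proposition 4.** *At every point of the compactification,*
$$2\operatorname{ord}v\ \ge\ \operatorname{ord}q^*-\operatorname{ord}q .$$

**Proof.** At points of $C$ this is clear. Let $t$ be a local coordinate at a puncture. We may make finite base changes.

Arrange that $\operatorname{ord}q=2m$. Divide $q$ and $q^*$ by $t^{2m}$, and divide $\omega$ and $\omega^*$ by $t^m$. This preserves (6), (8), (9), (10) and the desired inequality. So we may assume that $q(t)$ is holomorphic at $0$, with $q(0)\neq0$.

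All estimates below are for real $t\downarrow0$. Put $\ell=\log(1/t)$. By (9), it suffices to prove
$$\|v\|=O(|\omega^*|\,\ell). \tag{11}$$

*A semistable model.* After base change, semistable reduction extends the curves $\hat X_{q(t)}$ to a proper family over the disk with these properties:

- the total space is smooth;
- the central fibre is reduced and nodal, with smooth components $D_j$;
- $\Sigma$ consists of disjoint sections avoiding the nodes;
- the covering maps extend to a morphism from the total space to $X$.

Regard $\omega$ as a section of the relative dualizing sheaf, and let $a_j$ be its order along $D_j$. Fix $\varphi\in Q(X)$.

If $D_j$ dominates $X$, then $a_j=0$, and the pullback of $\varphi$ has order at least $0$ along $D_j$.

Suppose instead that $D_j$ is contracted to a point with local coordinate $z$. Near a general point of $D_j$ we have $z=t^bu$, with $b\ge1$ and $u$ a unit. Thus $dz^2/z=t^b\,du^2/u$ as a relative differential. Both $q(t)$ and $\varphi$ are holomorphic multiples of $dz^2/z$, so both vanish along $D_j$.

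Consequently $a_j\ge0$ for all $j$, and
$$\operatorname{ord}_{D_j}(\varphi/\omega)\ge
\begin{cases}0,&a_j=0,\\ 1-a_j,&a_j\ge1.\end{cases} \tag{12}$$

A nearby fibre consists of pieces close to the $D_j$, joined by necks $\{xy=t,\ |x|,|y|\le1\}$. We use the following estimate.

> $(*)$ Let a meromorphic relative form have poles only on $\Sigma$ and the central fibre, and order at least $b$ along each of a collection of components. Its integral over a fixed cycle avoiding $\Sigma$, carried by the corresponding pieces and the necks between them, is $O(t^b\ell)$. If the form has no poles along $\Sigma$, the same holds for relative cycles with boundary in $\Sigma$.

Indeed, after division by $t^b$ the form is bounded along the parts of the cycle in the pieces. On a neck it is a bounded multiple of $dx/x$, and crossing the neck contributes $O(\ell)$.

For an integer $a\ge1$, let $P_a$ be the union of the pieces with $a_j\ge a$ and the necks between them. Let
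$$r_a:H\to H^1(P_a,P_a\cap\Sigma;\mathbb C)$$
be restriction, and put $R_a=\ker r_a$. These are rational subspaces, with $R_1\subset R_2\subset\cdots$ and $R_a=H$ for large $a$.

*Claim 1: $r_a(U)\cap r_a(\bar U)=0$.*

A class $u\in U$ is represented by holomorphic forms $\eta_t$ that are single-valued and holomorphic in $t\ne0$. Their $L^2$ norms are constant. So they are locally bounded near the smooth points of the central fibre. By the Riemann and Hartogs extension theorems, they extend to a holomorphic section $\eta$ of the relative dualizing sheaf. By Fatou's lemma, $\eta|_{D_j}$ is square integrable, so it has no poles at the nodes.

Suppose $r_au=r_a\overline{u'}$ with $u,u'\in U$, and let $\eta,\eta'$ be the corresponding sections. On each $D_j$ with $a_j\ge a$, the holomorphic form $\eta$ and the anti-holomorphic form $\overline{\eta'}$ have the same periods. Both therefore vanish on $D_j$. Now $(*)$ gives $r_au=O(t\ell)$. Since $r_au$ is constant, it is zero.

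*Claim 2: $r_a\omega^*=O(\|v\|\,t^a\ell)$.*

By $(*)$, $r_a\omega=O(t^a\ell)$. Since $U$ is a fixed finite-dimensional space, we can write $\omega=\omega'+\omega''$, with $\omega'\in U\cap R_a$, $\omega''\in U$ and $\omega''=O(t^a\ell)$.

By (10) and Proposition 3(b), the vector $r_a\omega^*$ lies within $O(\|v\|t^a\ell)$ of $r_a(U)$. By (8), it lies in $r_a(\bar U)$. Claim 1 now gives Claim 2.

*Estimating the pairing.* Choose complements $R_{a+1}=R_a\oplus H_a$ for $a\ge1$, and put $H_0=R_1$. Write $\omega^*=\sum_{a\ge0}u_a$ with $u_a\in H_a$. For $a\ge1$, the component $u_a$ is a fixed linear function of $r_a\omega^*$. Hence
$$u_0=O(|\omega^*|),\qquad u_a=O(\|v\|\,t^a\ell)\quad(a\ge1).$$

A class in $H_a\subset R_{a+1}$ comes from $H^1(\hat X_q,P_{a+1}\cup\Sigma)$. By Lefschetz duality, pairing with it is integration over a cycle in the complement of $P_{a+1}\cup\Sigma$. Such a cycle can be pushed into the pieces with $a_j\le a$ and the necks between them.

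Apply $(*)$ and (12) to a fixed basis of $H_a$. This gives
$$\langle\varphi/\omega,u_0\rangle=O(|u_0|\,\ell),\qquad
\langle\varphi/\omega,u_a\rangle=O(|u_a|\,t^{1-a}\ell)\quad(a\ge1).$$
Let $\varphi$ run through a basis of $Q(X)$. By (6),
$$\|v\|\le \text{const}\cdot\big(|\omega^*|\,\ell+\|v\|\,t\ell^2\big).$$
Since $t\ell^2\to0$, the last term can be absorbed on the left. This proves (11). ∎

**Proof of Theorem B.** The inequality of Proposition 4 is unaffected by finite covers. So it holds at every point of the smooth projective model of $Z$. Applying $\sigma$ gives the companion inequality
$$2\operatorname{ord}v^*\ge\operatorname{ord}q-\operatorname{ord}q^* .$$
Adding the two shows that $v\otimes v^*$ has no poles. It is therefore constant.

Thus $v_\theta\otimes\bar v_\theta$ is a constant nonzero tensor, and the vectors $v_\theta$ lie in one complex line. We have shown this on a subarc. It follows on the whole arc by real-analyticity. ∎

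## 7. Proofs of Theorem A and the Corollary

**Lemma 5.** *Let $f:M\to\mathcal T$ be locally Lipschitz. For almost every $x\in M$, every real two-plane in $df_x(T_xM)$ whose unit circle is semialgebraic is a complex line.*

**Proof.** By Rademacher's theorem, $f$ is differentiable almost everywhere. Each $N\in\mathcal N$ is locally the zero set of a submersion $\psi$. The locally Lipschitz map $\psi\circ f$ has zero derivative at almost every point of its zero set. Since $\mathcal N$ is countable, $df_x(T_xM)\subset E_{f(x)}$ for almost every $x$.

A semialgebraic unit circle contains an algebraic arc, and that arc spans the plane. Now apply Theorem B. ∎

**Proof of Theorem A.** By Lemma 5, for almost every $x$, every real two-plane in $df_x(T_xM)$ is a complex line. Distinct complex lines meet only at the origin. A real vector space of dimension at least three contains distinct planes that share a line. Hence $\dim M=2$.

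Since $df$ is continuous and injective, $df_x(T_xM)$ is a complex line for every $x$. Locally, the image of $f$ is therefore the graph of a $C^1$ map satisfying the Cauchy–Riemann equations. These graphs give $M$ a complex structure for which $f$ is holomorphic. The structure is compatible with the metric, because the Teichmüller norm is invariant under unit complex scalars. ∎

**Proof of the Corollary.**

*Part 2.* A complex Finsler metric is Euclidean on every complex line $\mathbb Cu$. By Lemma 5, for almost every $x$, the map $df_x$ sends each such line isometrically onto a complex line. So $df(iu)=\pm i\,df(u)$. By continuity this holds at every point. The sign is constant, because the space of nonzero tangent vectors is connected.

*Part 1.* Combine part 2 with the theorem of [EKK] quoted in §1.

*Part 3.* We first show that a locally distance-preserving map $f$ is $C^1$. Since $\mathcal T$ is uniquely geodesic, for small $u$ the path $t\mapsto f(\exp_x(tu))$, $0\le t\le1$, is a constant-speed Teichmüller geodesic. Its initial velocity depends continuously on its endpoints [E], and hence on $(x,u)$. This velocity equals $df_x(u)$ wherever $f$ is differentiable. So the locally Lipschitz map $f$ has a derivative that agrees almost everywhere with a continuous function, and $f$ is $C^1$.

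By Theorem A, $M$ is a Riemann surface and $f$ is holomorphic. The image of a short geodesic segment lies in a Teichmüller disk, which is a closed complex submanifold of $\mathcal T$. By the identity theorem, all of $f(M)$ lies in that disk.

*Part 4.* A length-preserving map is locally Lipschitz. In a chart, apply Fubini's theorem to the lines in a countable dense set of directions. This shows that $df_x$ is a linear isometry onto its image for almost every $x$. In dimension at least three this contradicts Lemma 5, as in the proof of Theorem A. ∎
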